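\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{define}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Ha}{\mathcal H^1}
\newcommand{\D}{\mathcal D}
\newcommand{\e}{\varepsilon}
\newcommand{\spt}{{\rm spt}\,}
\newcommand{\pf}{\noindent{\it Proof}. }
\newcommand{\epf}{\hfill$\Box$\medskip}

\title{On the unit density flow of planar grain boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $\Gamma_0\subset\R^2$ be a compact rectifiable set of finite length whose complement has finitely many components, grouped into $N\geq2$ phases. We construct a global-in-time Brakke flow of grain boundaries from $\Gamma_0$ which has unit density. It is a $BV$ solution of the multiphase curvature flow, with no hypothesis on the convergence of energy. At almost every time the flow is a finite embedded network, each of whose junctions is a regular triple junction or a $60$ degree crossing of four different phases. If there are infinitely many components, the same holds after an arbitrarily short prescribed time.
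\end{abstract}
\maketitle

\section{Introduction}
A family of hypersurfaces is a mean curvature flow (MCF) if its normal velocity equals its mean curvature. When the hypersurfaces separate several regions, this models the motion of grain boundaries. Junctions and topological changes then force one to use weak solutions. Building on Brakke's work \cite{Brakke}, Kim and Tonegawa \cite{KT} proved that every closed rectifiable set which separates $\R^{n+1}$ and has at most exponential measure growth is the initial datum of a global Brakke flow, accompanied by continuously moving open grains.

That theorem leaves the multiplicity undetermined. For a set of times of positive measure, the varifold might count parts of the boundary several times, or carry boundaries which separate nothing. In that case the grains need not solve any equation by themselves, and Brakke's regularity theorem does not give regularity almost everywhere. Unit density is the hypothesis of the partial regularity statement \cite[Theorem 3.6]{KT}, and it is verified there only for a short time and under a density bound on $\Gamma_0$. The aim of this paper is to obtain it globally in time when $n=1$. In rough terms we prove the following.

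\begin{thm}\label{intro}
Let $\Gamma_0\subset\R^2$ be compact and countably $1$-rectifiable with finite length, and let $\R^2\setminus\Gamma_0$ be divided into $N\geq2$ open phases. If $\R^2\setminus\Gamma_0$ has finitely many components, there is a flow with all the properties in \cite[Theorem 1.1]{KT} which in addition has unit density and is a $BV$ solution. For a.e.\ $t$ it is a finite embedded network whose junctions are $120$ degree triple junctions or $60$ degree crossings of four different phases. In particular, only triple junctions occur if $N\leq3$. Without the finiteness assumption, the additional properties can be achieved on $(\tau,\infty)$ for any given $\tau>0$.
\end{thm}

We compare this with the known results. Stuvard and Tonegawa \cite{ST} showed that the grains can be made to move with the generalized mean curvature of the varifold, and that they form a $BV$ solution \emph{if} the flow has unit density. For $n=1$, Kim and Tonegawa \cite{KT2} showed that for a.e.\ $t$ their flow consists of $W^{2,2}$ curves meeting at angles of $0$, $60$ or $120$ degrees. Their description allows the curves to touch and to overlap. They suggested that some Brakke flow should have only triple junctions for a.e.\ $t$, and Theorem \ref{intro} confirms this for $N\leq3$ and finitely many initial grains.

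The existence theorems for $BV$ solutions in \cite{LS,LO,LSi} assume that the approximations lose no energy in the limit. With two phases, almost every level set of a level set flow has unit density \cite{ES}, and De Gennaro and Stuvard \cite{DS} recently obtained unit density for flat flows with initial entropy less than $2$. Laux and Takasao \cite{LT} obtained multiphase Brakke flows from an Allen--Cahn system and left their density open. To our knowledge, Theorem \ref{intro} is the first unconditional global existence theorem for unit density or $BV$ solutions with three or more phases and general initial networks.

In the classical theory of networks \cite{MNT,MNPS,GMP,INS}, global existence is obstructed by the multiplicity-one conjecture and by the possible accumulation of singular times; see \cite{MNP2}. Our construction avoids both. Along the way we prove that a classical flow becomes singular only if the length of an edge degenerates (Theorem \ref{long}). This is pointed out in \cite{INS} as a consequence of a conjecture on tangent flows, and is proved in \cite{MNP} for networks with two junctions.

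Sections 2 and 3 contain the definitions and the precise statements. Section 4 studies networks with bounded $L^2$ curvature, and Section 5 proves a sheeting theorem near multiple lines. Approximate flows are constructed in Section 6 and their limits in Section 7. Section 8 proves unit density, Section 9 completes the proof, and Section 10 lists what is not proved.

\section{Notation and preliminaries}
\subsection{Basic notation}
We write $U_r(p)$ and $B_r(p)$ for open and closed discs, and omit $p$ if $p=0$. For varifolds we follow \cite[Section 2]{KT}: $|\Gamma|$ is the unit density varifold of $\Gamma$, $\|V\|$ is the weight of $V$, and $h$ is its generalized curvature. The reduced boundary of $E_i$ is $\partial^*E_i$, with outer normal $\nu_i$. Measures converge weakly, and sets converge in $L^1_{loc}$.

\subsection{Flows of grains}
\begin{define}\label{fg}
A \emph{flow of grains} consists of $1$-varifolds $\{V_t\}_{t\geq0}$ of bounded mass, supported in a fixed disc, and partitions $E(t)=(E_1(t),\dots,E_N(t))$ of $\R^2$ up to null sets, with the following properties.
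\begin{itemize}
\item[(a)] For a.e.\ $t$, $V_t$ is integral and has generalized curvature $h$, and $\int_0^\infty\!\int|h|^2d\|V_t\|dt<\infty$.
\item[(b)] For $0\leq t_1<t_2$ and $0\leq\phi\in C^1_c(\R^2\times[0,\infty))$,
\begin{equation}\label{brakke}
\|V_t\|(\phi)\Big|_{t_1}^{t_2}\leq\int_{t_1}^{t_2}\!\!\int(-\phi|h|^2+\nabla\phi\cdot h+\partial_t\phi)\,d\|V_t\|dt .
\end{equation}
\item[(c)] $\|\nabla\chi_{E_i(t)}\|\leq\|V_t\|$ for all $t$, and for the same $t_1,t_2,\phi$,
\begin{equation}\label{vol}
\int_{E_i(t)}\phi\,dx\Big|_{t_1}^{t_2}=\int_{t_1}^{t_2}\Big(\int_{E_i(t)}\partial_t\phi\,dx+\int_{\partial^*E_i(t)}\phi\,h\cdot\nu_i\,d\Ha\Big)dt .
\end{equation}
\end{itemize}
\end{define}
By \eqref{vol}, $t\mapsto\chi_{E_i(t)}$ is $\frac12$-H\"older continuous in $L^1$. Flows can be \emph{concatenated}: if $E'(0)=E(t_1)$ and $\|V'_0\|\leq\|V_{t_1}\|$, then following $(V,E)$ on $[0,t_1]$ and $(V',E')$ afterwards gives a flow of grains. We set $d\mu:=d\|V_t\|dt$. The next facts are \cite[Lemmas 10.1, 10.6, 10.12 and Corollary 10.8]{KT}, whose proofs use only (a) and (b).

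\begin{lemma}\label{supp}
{\rm(1)} For $t>0$, the set $\{x:(x,t)\in\spt\mu\}$ contains $\spt\|V_t\|$ and has finite $\Ha$ measure.
{\rm(2)} If $(x,t)\in\spt\mu$ and $t>0$, there are $c,c'\in(0,1)$ with $\|V_{t-c'r^2}\|(B_r(x))\geq cr$ for all small $r$.
{\rm(3)} If $\|V_0\|(U_r(x))=0$, then $\|V_t\|(U_{\sqrt{r^2-2t}}(x))=0$ for $t<r^2/2$.
\end{lemma}

\subsection{Networks}
A \emph{network} $\Gamma$ is a finite, possibly empty, union of smooth compact arcs and closed curves, called \emph{edges}. They are embedded and disjoint, except that the ends of the arcs meet in threes at $120$ degrees, at the \emph{junctions}. We write $\xi$ for a unit tangent, $\vec\kappa$ for the curvature vector and $\kappa$ for the curvature. Integrals over $\Gamma$ are with respect to $\Ha$. The components of $\R^2\setminus\Gamma$ are the \emph{cells}.

Each cell carries a \emph{phase} in $\{1,\dots,N\}$. The network is \emph{reduced} if the two sides of every edge have different phases. Its \emph{complexity} is the number of junctions plus the number of cells. By Euler's formula there are at most twice as many junctions as cells. We use three elementary operations.

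\emph{Smoothing.} A finite embedded graph with piecewise smooth edges and vertices of degree $2$ or $3$ becomes a network of the same topological type after a change in arbitrarily small discs about its vertices and corners. The added length is arbitrarily small. We make the edges straight near each junction so modified.

\emph{Cleaning.} Erase all edges with the same phase on both sides, and smooth. The result is reduced. If anything was erased, the complexity drops.

\emph{Removing a cell.} Give a bounded cell the phase of an adjacent cell, and clean. The complexity drops.

\subsection{The classical flow}\label{classical}
Near each junction, all our networks are straight or are time slices of a smooth flow, so the compatibility conditions of all orders hold. Such a network has a smooth flow $\Gamma(t)$ with normal velocity $\vec\kappa$ on a maximal interval $[0,T)$. The flow stays embedded and stays in the convex hull of $\Gamma(0)$. If $T<\infty$, then either the curvature is unbounded or the edge lengths are not bounded away from zero \cite{MNT,MNPS,GMP}. With $\mu_t:=\Ha\lfloor_{\Gamma(t)}$,
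\begin{equation}\label{smooth}
\frac{d}{dt}\mu_t(\phi)=\int_{\Gamma(t)}(-\phi\kappa^2+\nabla\phi\cdot\vec\kappa+\partial_t\phi).
\end{equation}
Huisken's monotonicity formula \cite{Huisken} holds \cite{MNT}. It bounds the length ratios and defines the Gaussian density $\Theta(x_0,T)$. By \cite[Theorem 1.3]{INS}, the curvature is bounded near $(x_0,T)$ if the Gaussian density ratios at all nearby points and small scales are at most a constant less than $\sqrt{2\pi/e}$. Since $\sqrt{2\pi/e}>3/2$, monotonicity shows that this applies whenever $\Theta(x_0,T)\leq3/2$.

A graph moves by curvature if $u_t=u_{xx}/(1+u_x^2)$. The difference $w=v-u$ of two solutions satisfies
\begin{equation}\label{lin}
w_t=aw_{xx}+bw_x,\qquad a=(1+v_x^2)^{-1},\quad |b|\leq|u_{xx}|(|u_x|+|v_x|).
\end{equation}

\section{Main results}
\subsection{Main existence theorem}
\begin{define}\label{good}
A time $t>0$ is \emph{good} for a flow of grains if $\Sigma:=\spt\|V_t\|$ has the following properties.
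\begin{itemize}
\item[(a)] $\Sigma$ is a finite union of $W^{2,2}$ arcs and closed curves, embedded and disjoint except at the ends of the arcs. We have $V_t=|\Sigma|$, and the two sides of each curve lie in different phases.
\item[(b)] Each endpoint is a $120$ degree triple junction, or a \emph{crossing}: four arcs meet at consecutive angles of $60,120,60,120$ degrees, and the four sectors lie in four different phases.
\item[(c)] If $x\notin\Sigma$, then $(x,t)\notin\spt\mu$. If $x\in\Sigma$ is not an endpoint, then $\spt\mu$ is a smooth curvature flow in a space-time neighborhood of $(x,t)$.
\end{itemize}
\end{define}

\begin{thm}\label{main}
Let $\Gamma_0\subset\R^2$ be compact and countably $1$-rectifiable with $\Ha(\Gamma_0)<\infty$. Let $E_{0,1},\dots,E_{0,N}$ be disjoint non-empty open sets with union $\R^2\setminus\Gamma_0$, where $N\geq2$, and put $\Gamma_0^*:=\cup_i\partial^*E_{0,i}$. Let $\tau>0$. If $\R^2\setminus\Gamma_0$ has finitely many components, $\tau=0$ is also allowed. Then there is a flow of grains such that:
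\begin{itemize}
\item[(1)] $V_0=|\Gamma_0|$, $E_i(0)=E_{0,i}$, and $\|V_t\|(\R^2)+\int_0^t\!\int|h|^2d\|V_s\|ds\leq\Ha(\Gamma_0^*)$ for $t>0$.
\item[(2)] The sets $\{(x,t):x\in E_i(t)\}$ are disjoint and open in $\R^2\times[0,\infty)$, and for $t>0$,
\[
\Gamma(t):=\R^2\setminus\cup_iE_i(t)=\cup_i\partial E_i(t)=\{x:(x,t)\in\spt\mu\}.
\]
\item[(3)] Almost every $t>\tau$ is good.
\end{itemize}
\end{thm}

\begin{cor}\label{BV}
If $\R^2\setminus\Gamma_0$ has finitely many components, there is a unit density Brakke flow from $\Gamma_0$ on $[0,\infty)$ whose grains form a $BV$ solution.
\end{cor}
Indeed, take $\tau=0$. For a.e.\ $t$ we have $V_t=|\cup_i\partial^*E_i(t)|$, so $h$ is the curvature of the reduced boundaries in the weak sense. By \eqref{vol} their velocities are $h\cdot\nu_i$, and (1) is the energy inequality. These are the conditions defining a $BV$ flow in \cite[Section 2]{ST}.

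\begin{thm}\label{long}
If the classical flow of a network has maximal time $T<\infty$, then the length of its shortest edge has lower limit $0$ as $t\to T$.
\end{thm}

\subsection{Outline of the proof}
We follow the classical flow until an edge is very short. Then we remove a tiny cell or shorten the network in a small disc. This step is modelled on the area reducing deformations of \cite{Brakke,KT}, but it never increases the complexity. The limits of these approximations are flows of grains.

The main analytic step shows that junctions cannot enter a region where the flow is close to a multiple line and dissipates little. The strong maximum principle then applies to the individual sheets, and shows that multiplicity can only come from a whole cell of vanishing area. We do not show that such cells never appear. At the first time one does, we remove it from the approximations and restart. This changes the later flow, but lowers the complexity, so it is needed only finitely often.

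\section{Networks with square-integrable curvature}
\begin{lemma}\label{path}
Let $U$ be an open disc and let $\Gamma^k$ be networks with $\int_{\Gamma^k\cap U}|\kappa|\to0$. Suppose their length measures converge in $U$ to a measure supported on finitely many disjoint chords. Then each compact subset of $U$ contains no junction for large $k$.
\end{lemma}
\pf Suppose junctions $q_k$ converge to $q\in U$. Let $e$ be a unit normal to the chord through $q$, or any unit vector if there is no such chord. At any junction, some outgoing tangent has $\xi\cdot e\geq1/2$. Start at $q_k$, follow such an edge, and repeat at each junction. For large $k$ we have $\xi\cdot e\geq1/3$ along the whole path in $U$. Hence no edge is repeated and the path reaches $\partial U$. For small $\rho$, its part in $B_\rho(q)\setminus U_{\rho/2}(q)$ has length at least $\rho/2-o(1)$ and stays a definite distance from the chords. This contradicts the convergence. \epf

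We shall use a basic planar fact: if $X,Y$ are disjoint path-connected compact subsets of a closed disc $D$, then $Y\cap\partial D$ lies in one component of $\partial D\setminus X$. In particular, $C^1$ limits of disjoint arcs do not cross transversally.

\begin{lemma}\label{static}
Let $\Gamma^j$ be networks in a fixed disc with length at most $L$ and $\int_{\Gamma^j}\kappa^2\leq K$. Then their complexities are bounded. Along a subsequence they have the same combinatorial type and labels, and each edge is either \emph{short}, meaning that it shrinks to a point, or \emph{long}, meaning that it converges in $C^1$ and weakly in $W^{2,2}$ to an immersed curve. Let $J$ be the set of limits of junctions.
\begin{itemize}
\item[(1)] $|\Gamma^j|$ converges to an integral varifold $V$, and the phases $E^j_i$ converge to sets $E_i$. For continuous $g$ and $\phi\geq0$,
\begin{gather*}
\int_{\Gamma^j}g\cdot\vec\kappa\to\int g\cdot h\,d\|V\|,\qquad \int\phi|h|^2d\|V\|\leq\liminf_j\int_{\Gamma^j}\phi\kappa^2,\\
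\int_{\partial E^j_i}\phi\,\vec\kappa\cdot\nu_i\to\int_{\partial^*E_i}\phi\,h\cdot\nu_i .
\end{gather*}
\item[(2)] For $q\in J$, the junctions and short edges tending to $q$ form a connected graph, the \emph{cluster} at $q$. No limit of a long edge passes through $q$ at an interior parameter value. Call the ends of long edges at $q$ the \emph{legs}. Their outgoing unit tangents sum to zero and differ by multiples of $60$ degrees.
\end{itemize}
\end{lemma}
\pf Put $W=\sqrt{LK}\geq\int_{\Gamma^j}|\kappa|$. There are at most $W/2\pi$ closed edges, and each has length at least $4\pi^2/K$. Testing the first variation with $(x-p)/\max\{|x-p|,r\}$ gives $\Ha(\Gamma^j\cap B_r(p))\leq Wr$. Fix $\rho$ with $\sqrt{2\rho WK}\leq\pi/12$. About any $p$ there is a circle of radius in $(\rho,2\rho)$ which avoids the junctions and meets $\Gamma^j$ transversally in at most $2W$ points. In the disc it bounds, $\int|\kappa|\leq\pi/12$.

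Consider one component of the network in this disc, with $n$ points on the circle. As observed in \cite{INS}, the tangent angle modulo $\pi/3$ is continuous on it. After a rotation, each piece of an edge is therefore within $\pi/12$ of one of the directions $0,\pi/3,-\pi/3$, modulo $\pi$. Call it level, rising or falling accordingly. Read from left to right, a junction is of one of two kinds. Either a rising edge from below and a falling edge from above merge into a level edge, or a level edge splits into a rising edge above and a falling edge below.

The rising and level edges thus form at most $n$ disjoint graphs over intervals of the $x$-axis, with ends on the circle. So do the falling and level edges. A graph of the first family meets one of the second only along level edges, and passes from below to above it each time. Hence the two share at most one level edge, and the component has at most $2n^2$ junctions. Covering the fixed disc by finitely many such discs bounds the number of edges, and so the complexity. The convergence of the edges follows.

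(1) Short edges contribute $o(1)$ to the integrals which are linear in $\vec\kappa$. Two $W^{2,2}$ curves have the same curvature vector a.e.\ on their intersection. So $h$ equals the curvature vector of each limit edge a.e.\ on that edge. The assertions follow from the weak convergence of each long edge. For the last one we also use that the oriented limits of the edges of $\partial E_i^j$ add up to the Gauss--Green measure of $E_i$.

(2) Let $X$ be a connected component of the graph of junctions and short edges tending to $q$. For any unit vector $e$, the path in the proof of Lemma \ref{path} leaves $X$ along a leg whose limit direction has $\xi\cdot e\geq1/2$. So consecutive legs of $X$ make angles of at most $120$ degrees. Extend $X$ along its legs to a small fixed circle about $q$. For large $j$, the resulting points divide the circle into arcs of at most $130$ degrees.

A second component, or a long edge passing through $q$, would give a connected set disjoint from the extended $X$. Its points on the circle would not lie in any arc of $130$ degrees. This contradicts the planar fact. The last assertion holds because the total curvature of the short edges tends to $0$. \epf

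\section{Sheeting theorem}
\subsection{Flows with flips}
\begin{define}\label{flipdef}
A \emph{flip} replaces a network $\Gamma$ by a network $\Gamma'$ of no larger complexity such that, for a closed disc $D$ of radius $R$ containing a junction of $\Gamma$, the two networks and their phases agree outside $D$, and the \emph{gain} satisfies
\[
g:=\Ha(\Gamma)-\Ha(\Gamma')\geq R/50 .
\]
A \emph{flow with flips} is a classical flow interrupted at finitely many times by one flip each. At these times, $\Gamma(t)$ denotes the network before the flip. The \emph{dissipation} $\D(U)$ over a time interval is $\iint_{\Gamma(t)\cap U}\kappa^2$ plus the gains of all flips whose discs meet $U$.
\end{define}
These notions are invariant under parabolic scaling. For $\phi\geq0$, a flip changes $\int_\Gamma\phi$ by an amount $\Delta$ with
\begin{equation}\label{jump}
-\|\phi\|_\infty g-2R\|\nabla\phi\|_\infty\Ha(\Gamma'\cap D)\leq\Delta\leq2R\|\nabla\phi\|_\infty\Ha(\Gamma'\cap D).
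\end{equation}
Together with \eqref{smooth} this gives, for $0\leq\phi\in C_c^1(U)$ and $\D=\D(U)$ over $[s,t]$,
\begin{equation}\label{drift}
|\mu_t(\phi)-\mu_s(\phi)|\leq\|\phi\|_\infty\D+\|\nabla\phi\|_\infty\big(\sqrt{(t-s)\Lambda\D}+100\Lambda'\D\big).
\end{equation}
Here $\Lambda$ bounds the length in $\spt\phi$ during $[s,t]$, and $\Lambda'$ bounds $\Ha(\Gamma'\cap D)$ for the flips meeting $\spt\phi$. Note that $\Ha(\Gamma'\cap D)\leq\Ha(\Gamma\cap D)$.

\subsection{Passing to a smaller scale}
We call $\Gamma$ \emph{$(m,r)$-sheeted at $p$} if it has no junction in $U_{2r}(p)$ and at most $m$ components of $\Gamma\cap U_{2r}(p)$ meet $B_r(p)$.

\begin{lemma}\label{step}
For $m\in\mathbb N$ and $A\geq1$ there is $\e>0$ with the following property. Consider a flow with flips on $[s,t_0]$, where $t_0-s\leq Ar^2$, and let $s'\in[s,t_0]$. Suppose that $\Gamma(s)$ is $(m,r)$-sheeted at $p$, that
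\[
\sup_{t\in[s,t_0]}\mu_t(U_{2r}(p))\leq(8m+4)r,\qquad \D(U_{2r}(p))\leq\e r,
\]
and that $\int_{\Gamma(t)\cap U_{2r}(p)}\kappa^2\leq\e/r$ for $t=s$ and $t=s'$. Then $\Gamma(s')$ is $(m,r/4)$-sheeted at $p$, and $\sup_{t\in[s,t_0]}\mu_t(U_{r/2}(p))\leq(8m+4)r/4$.
\end{lemma}
\pf Take $p=0$ and $r=1$, and consider a sequence of flows with $\e\to0$. At times $s$ and $s'$ the total curvature in $U_2$ tends to $0$. Along a subsequence, the components of $\Gamma(s)\cap U_2$ meeting $B_1$ converge in $C^1$ to chords, any two of which are equal or disjoint in $U_2$. So $\mu_s$ converges in $U_1$ to a sum $\sigma$ of at most $m$ chords.

Flip discs meeting $U_1$ have radii tending to $0$, so they lie in $U_2$. By \eqref{drift}, $\mu_t\to\sigma$ in $U_1$ uniformly for $t\in[s,t_0]$. Since $\sigma(U_1)\leq2m$, the length bound follows. By Lemma \ref{path}, $\Gamma(s')$ has no junction in $U_{1/2}$. The components of $\Gamma(s')\cap U_{1/2}$ meeting $B_{1/4}$ then converge to chords whose sum is at most $\sigma$. Hence there are at most $m$ of them. \epf

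\subsection{Flows close to a multiple line}
\begin{thm}\label{sheet}
Let $\Gamma^k(t)$, $t\in[a_k,b_k]$, be flows with flips, with $b_k-a_k$ bounded. Suppose that
\begin{itemize}
\item[(1)] $\sup_{k,t}\mu^k_t(U_8)<\infty$ and $\D^k(U_8)\to0$,
\item[(2)] $\int_{\Gamma^k(a_k)\cap U_8}\kappa^2\to0$, and $\mu^k_{a_k}$ converges in $U_8$ to the $x$-axis with multiplicity $m\geq1$.
\end{itemize}
Then, for large $k$ and all $t\in[a_k,b_k]$, the set $\Gamma^k(t)\cap(-1,1)^2$ consists of $m$ graphs $u_1<\dots<u_m$ moving by curvature. They tend to $0$ in $C^1$ uniformly in $t$, and with all derivatives where $t-a_k$ is bounded away from $0$.
\end{thm}
\pf By \eqref{drift}, $\mu^k_t$ converges in $U_8$ to the multiple axis uniformly in $t$. By Lemma \ref{path}, $\Gamma^k(a_k)$ has no junction in $U_6$ for large $k$.

{\it Step 1: choice of a circle.} Let $\omega_k$ be the image under $(x,t)\mapsto|x|$ of the dissipation in $U_8$, where the gain of each flip is placed at the center of its disc. By the weak $(1,1)$ maximal inequality there are $\rho_k\in(3,4)$ and $\e_k\to0$ such that
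\[
\omega_k([\rho_k-r,\rho_k+r])\leq\e_kr\quad\text{for all }r>0.
\]
If a flip disc of radius $R$ comes within distance $r\leq4$ of $\partial B_{\rho_k}$ and meets $U_8$, then $R/50\leq\e_k(r+R)$. For large $k$ this forces $R\leq r$. So no flip disc meets $\partial B_{\rho_k}$, and
\begin{equation}\label{allscales}
\D^k(U_r(p))\leq2\e_kr\quad\text{for }p\in\partial B_{\rho_k},\ 0<r\leq4 .
\end{equation}

{\it Step 2: no junction reaches this circle.} Fix $p\in\partial B_{\rho_k}$ and $t_0\in(a_k,b_k]$, and put $r_i=4^{-i}$. Let $s_i=a_k$ if $i=0$ or $t_0-r_i^2<a_k$. Otherwise, use \eqref{allscales} to choose $s_i\in[t_0-r_i^2,t_0-r_i^2/2]$ with
\[
\int_{\Gamma^k(s_i)\cap U_{8r_i}(p)}\kappa^2\leq32\e_k/r_i .
\]
The $s_i$ are nondecreasing, and $t_0-s_i\leq Ar_i^2$ with $A$ independent of $k,p,t_0$. Let $m'$ be an integer bounding the lengths in (1). Then $\Gamma^k(a_k)$ is $(m',1)$-sheeted at $p$, because each component in question has length at least $2$.

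For large $k$, independently of $p$ and $t_0$, Lemma \ref{step} now applies inductively. It shows that $\Gamma^k(s_i)$ is $(m',r_i)$-sheeted at $p$ for every $i$. If $p$ were a junction of $\Gamma^k(t_0)$, then $\Gamma^k(s_i)$ would have a junction within $O(r_i^2)$ of $p$ for large $i$, since the flow is smooth just before $t_0$. This is impossible.

Initially $B_{\rho_k}$ contains no junction. Junctions move continuously between flips and do not reach $\partial B_{\rho_k}$. Each flip disc contains a junction and avoids this circle. By induction over the flips, all junctions and flip discs stay outside $B_{\rho_k}$. So $\Gamma^k(t)\cap U_3$ is a smooth flow of embedded curves.

{\it Step 3: the curves are flat.} We localize the monotonicity of total curvature \cite{Alt}. In the normal parametrization, $\kappa_t=\kappa_{ss}+\kappa^3$ and $\partial_t\,ds=-\kappa^2ds$. So $f=(\kappa^2+\beta^2)^{1/2}$ satisfies $f_t\leq f_{ss}+\kappa^2f$. For $0\leq\phi\in C_c^2(U_3)$ we obtain
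\[
\frac{d}{dt}\int f\phi\leq\int f\big(\|\nabla^2\phi\|+2|\kappa||\nabla\phi|\big).
\]
Integrate in time and let $\beta\to0$. By (1) and (2), $\int_{\Gamma^k(t)\cap U_{5/2}}|\kappa|\to0$ uniformly in $t$. Hence every component of $\Gamma^k(t)\cap U_{5/2}$ meeting $B_2$ is $C^1$ close to a chord. By the convergence of $\mu_t^k$, that chord lies on the $x$-axis and there are $m$ such components. Interior estimates for graphs \cite{EH} give the higher derivatives. \epf

\section{Construction of approximate flows}
\subsection{Proof of Theorem \ref{long}}
Suppose the edge lengths are bounded away from zero. Then the curvature is unbounded near some point $(x_0,T)$, so $\Theta:=\Theta(x_0,T)>3/2$ by Section \ref{classical}. Take any $r_k\to0$ and put $\Gamma^k(t)=r_k^{-1}(\Gamma(T+r_k^2t)-x_0)$. The lengths are locally uniformly bounded. By the monotonicity formula,
\begin{equation}\label{shr}
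\vec\kappa+\frac{x^\perp}{2|t|}\to0\quad\text{in }L^2_{loc}
\end{equation}
in space-time, and, along a subsequence, on the time slice for a.e.\ $t<0$.

Fix such a $t$. The edge lengths tend to infinity. So, along any further convergent subsequence, the edges converge locally in $C^1$ to infinitely long curves with $\vec\kappa=-x^\perp/2|t|$. On such a curve $\kappa=c\exp(|x|^2/4|t|)$, as in \cite{AL}. If $c\neq0$, then $|\kappa|\leq|x|/2|t|$ confines the curve to a bounded set, contrary to the length bound. Thus every limit curve lies on a line through $0$, and any limit of junctions is at $0$.

If there is such a junction, the argument for Lemma \ref{static}(2), which is local, excludes all curves except its three rays. This gives $\Theta=3/2$, a contradiction. So the limit consists of lines through $0$, which cannot cross. It is a single line of multiplicity $m=\Theta\geq2$.

In particular $x^\perp\to0$ in $L^2_{loc}$ for a.e.\ $t$. By dominated convergence and \eqref{shr}, the dissipation tends to $0$ on compact subsets of $\R^2\times(-\infty,0)$. We may therefore apply Theorem \ref{sheet}, rescaled, from a time in $(-3,-2)$. After a rotation and along a subsequence, $\Gamma^k(t)\cap(-20,20)^2$ consists for $t\in[-1,-1/4]$ of $m$ graphs tending smoothly to $0$.

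We finish with a simple form of the separation argument of Bamler and Kleiner \cite{BK}. Let $G(r)$ be the least distance between two points of $\Gamma(T-r^2)\cap B_{10r}(x_0)$ which lie in different components of $\Gamma(T-r^2)\cap U_{20r}(x_0)$. Since the sequence $r_k$ was arbitrary, $0<G(r)=o(r)$ as $r\to0$.

Let $w$ be the difference of two consecutive graphs. Then $w(x,-1)\geq G(r_k)/r_k$ for $|x|\leq9$. For large $k$, the function $1-(x^2+3(t+1))/81$ is a subsolution of \eqref{lin} on $|x|\leq9$, and it is nonpositive at $|x|=9$. Hence
\[
w(x,-1/4)\geq0.66\,G(r_k)/r_k\quad\text{for }|x|\leq5 .
\]
The slopes tend to $0$, so $G(r_k/2)\geq0.6\,G(r_k)$ for large $k$. Thus $G(r/2)\geq0.6\,G(r)$ for all small $r$. Iterating this contradicts $G(r)=o(r)$. \epf

\subsection{Length reducing deformation}
\begin{lemma}\label{flip}
For $M,L,\eta>0$ there is $\delta>0$ with the following property. Suppose $\Gamma$ has complexity at most $M$, length at most $L$, and an edge of length at most $\delta$. Then either $\Gamma$ has a cell of diameter at most $2\eta$, or it admits a flip with $\delta\leq R\leq\eta$ and $\Ha(\Gamma'\cap D)\leq\eta$. The flip can be made within any open disc containing $\Gamma$.
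\end{lemma}
\pf Put $Q=400(M+2)$, fix an integer $n>M+8L/\eta$, and let $\delta=Q^{-n-1}\eta$. Let $p$ lie on the given edge. We may assume that $\Gamma\cap B_\eta(p)$ contains no closed curve, since such a curve would enclose a small cell.

Among the annuli $U_r(p)\setminus U_{r/Q}(p)$ with $r=Q^2\delta,\dots,Q^{n+1}\delta$, choose one which contains no junction and carries length at most $\eta/8$. By the coarea formula there is $\rho\in(r/4,r/2)$ such that $\Gamma$ meets $\partial B_\rho(p)$ transversally in at most $\eta/2r$ points. The components of $\Gamma\cap B_\rho(p)$ are trees with leaves on this circle. By the planar fact, their sets of leaves have disjoint convex hulls.

Replace each tree by a shortest connected set containing its leaves. This Steiner tree consists of segments in the convex hull which meet at angles of at least $120$ degrees. In particular it has degree at most $2$ at each point of the circle. The new trees are disjoint and are no longer than the old ones. By comparison with radii, their total length is at most $\eta/4$. They connect the same sets of leaves as before. So the new graph has corresponding cells, to which we give the same phases, and the same number of vertices of degree $3$.

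The tree containing the given edge has $k$ leaves with $4\leq k\leq M+2$, and its junctions lie in $U_{r/Q}(p)$. Its length is therefore at least $k\rho(1-4/Q)\geq(k-0.01)\rho$. Two of its leaves subtend an angle of at most $90$ degrees at $p$. These two and $p$ can be connected with length at most $2\rho\sin75^\circ<1.94\rho$. Joining the other leaves to $p$ by radii shows that the Steiner tree has length at most $(k-0.06)\rho$. After smoothing, the gain is at least $0.04\rho$. Take $D=B_{2\rho}(p)$. \epf

\subsection{Approximate flows}
A \emph{reduction} replaces a network $\Gamma$ by a reduced network $\Gamma'$ of smaller complexity. Its \emph{cost} is $\Ha(\Gamma'\setminus\Gamma)$ plus the area on which the phase changes. An \emph{$\eta$-flow} is a classical flow of reduced networks on $[0,\infty)$, interrupted at finitely many times by one flip or one reduction each, such that:
\begin{itemize}
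\item[(a)] every flip has $R\leq\eta$ and $\Ha(\Gamma'\cap D)\leq\eta$;
\item[(b)] the total cost of the reductions is at most $\eta$.
\end{itemize}
The complexity is nonincreasing along an $\eta$-flow.

\begin{prop}\label{exist}
For $\eta\in(0,1)$, every reduced network in $U_{R_0}$ is the initial datum of an $\eta$-flow in $U_{R_0}$.
\end{prop}
\pf Let $M$ and $L$ be the initial complexity and length. Take $\delta$ from Lemma \ref{flip} for $M$, $L+1$ and $\eta'=\eta/10M$. Run the classical flow for a short positive time, and then until some edge has length at most $\delta$. By Theorem \ref{long}, no singularity occurs earlier.

If there is a cell of diameter at most $2\eta'$, remove it. Otherwise perform the flip of Lemma \ref{flip}. If the result is not reduced, clean it, and count the flip and the cleaning together as one reduction. Then repeat. There are at most $M$ reductions, each of which can be made with cost at most $10\eta'$. Every flip gains at least $\delta/50$, so there are finitely many flips. After the last interruption the classical flow exists for all time. \epf

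\section{Existence of limit measures and Brakke's inequality}
From now on all networks lie in a fixed disc $U_{R_0}$. For a sequence of $\eta_j$-flows $\Gamma^j(t)$, write $\mu^j_t$ for the length measures, $E^j(t)$ for the phases, and $K_j(t)=\int_{\Gamma^j(t)}\kappa^2$. If the initial lengths are at most $L$, then all lengths are at most $L+1$, and
\begin{equation}\label{energy}
\int_0^\infty K_j(t)\,dt+\sum_{\rm flips}g\leq L+1 .
\end{equation}

\begin{prop}\label{limit}
Let $\eta_j\to0$, and let the initial lengths be at most $L$. Along a subsequence, $\mu^j_t\to\mu_t$ and $E^j(t)\to E(t)$ for every $t\geq0$, and there is a flow of grains $(V_t,E(t))$ with $\|V_t\|=\mu_t$.
\end{prop}
\pf By \eqref{jump} and \eqref{energy}, the flips together increase $\mu_t^j(\phi)$ by at most $100(L+1)\eta_j\|\nabla\phi\|_\infty$. They change the phases on an area of at most $50\pi(L+1)\eta_j$. The reductions contribute $O(\eta_j)$ to both quantities. Hence \eqref{brakke} and \eqref{vol} hold for $\Gamma^j$, with $\vec\kappa$ in place of $h$, up to errors $o(1)$.

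For $0\leq\phi\in C_c^2(\R^2)$ we have $-\phi\kappa^2+\nabla\phi\cdot\vec\kappa\leq C_\phi$. So $\mu^j_t(\phi)-C_\phi(L+1)t$ is nonincreasing up to $o(1)$. Also, $E^j_i(t)$ and $E^j_i(s)$ differ by an area of at most $(L+1)\sqrt{|t-s|}+o(1)$. Helly's theorem and $BV$ compactness give the convergence for every $t$. Lower semicontinuity gives $\|\nabla\chi_{E_i(t)}\|\leq\mu_t$.

By Fatou's lemma, $\liminf_jK_j(t)<\infty$ for a.e.\ $t$. For such $t$, Lemma \ref{static} shows that $\mu_t$ is the weight of an integral varifold $V_t$. This varifold is determined by $\mu_t$. So the conclusions of Lemma \ref{static}(1) hold along every subsequence on which $K_j(t)$ is bounded. At the remaining times let $V_t$ be any varifold with weight $\mu_t$. For $\beta>0$ and a.e.\ $t$ we then have
\[
\int(\phi+\beta)|h|^2d\mu_t\leq\liminf_j\int(\phi+\beta)\kappa^2d\mu^j_t .
\]
Integrate in $t$, and let $\beta\to0$ using \eqref{energy}. This gives Definition \ref{fg}(a) and the lower semicontinuity of the quadratic term in \eqref{brakke}.

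Let $F_j(t)$ be either $\int_{\Gamma^j(t)}\nabla\phi\cdot\vec\kappa$ or $\int_{\partial E^j_i(t)}\phi\,\vec\kappa\cdot\nu_i$, and let $F(t)$ be the corresponding expression for the limit. These functions are bounded in $L^2(dt)$. For each $A$, the function $(F_j-F)\chi_{\{K_j\leq A\}}$ tends to $0$ a.e.\ and is dominated by $C\sqrt A+|F|$. The set $\{K_j>A\}$ has measure at most $(L+1)/A$. Letting $j\to\infty$ and then $A\to\infty$ gives $\int F_j\,dt\to\int F\,dt$. This proves \eqref{brakke} and \eqref{vol}. \epf

\section{Unit density theorem}
Let $\sigma$ be a finite measure and $E$ a partition. We say that $(\sigma,E)$ is \emph{of class $M$} if there are reduced networks of complexity at most $M$ whose phases converge to $E$ and whose length measures converge to a measure $\sigma'\leq\sigma$.

\begin{thm}\label{unit}
In Proposition \ref{limit}, suppose that the initial complexities are at most $M$. Suppose also that $(\mu_t,E(t))$ is not of class $M-1$ for any $t\in[0,t_1)$. Then a.e.\ $t\in(0,t_1)$ is good.
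\end{thm}
\pf Fix $t<t_1$. For large $j$ there is no reduction before time $t$, since otherwise the networks $\Gamma^j(t)$ would show that $(\mu_t,E(t))$ is of class $M-1$. Similarly, since cells can be removed,
\begin{equation}\label{noghost}
\text{along no subsequence does a cell of $\Gamma^j(t)$ have area tending to $0$.}
\end{equation}

Let $\lambda_j$ be the measure $K_j(t)dt+\sum g\,\delta_t$ on the time axis, where the sum is over the flips. By \eqref{energy} we may assume $\lambda_j\to\lambda$. Almost every $t_0\in(0,t_1)$ satisfies
\begin{equation}\label{typ}
\liminf_jK_j(t_0)<\infty,\qquad \lambda([t_0-s,t_0+s])=O(s)\quad\text{as }s\to0 .
\end{equation}
We show that such a $t_0$ is good. Pass to a subsequence for which Lemma \ref{static} applies to $\Gamma^j(t_0)$, and put $\Sigma=\spt\mu_{t_0}$.

{\it Step 1: blow-up.} Fix $x_0\in\R^2$. The tangent cone $\mathcal C$ of $\mu_{t_0}$ at $x_0$ is a finite sum of rays, possibly zero. Take $r_k\to0$, let $j_k\to\infty$ sufficiently fast, and consider the flows
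\[
r_k^{-1}\big(\Gamma^{j_k}(t_0+r_k^2t)-x_0\big)
\]
on any fixed bounded time interval. By \eqref{typ} their total dissipation is $O(r_k)$. Their total length is $O(1/r_k)$, their flips satisfy $\Ha(\Gamma'\cap D)\leq\eta_{j_k}/r_k\leq1$, and their length measures at $t=0$ converge to $\mathcal C$.

A first use of \eqref{drift}, with $\Lambda=O(1/r_k)$, shows that the lengths are locally bounded, uniformly in $t$. A second use, with $\Lambda=O(1)$, shows that the length measures converge to $\mathcal C$ uniformly in $t$. Moreover, every unit time interval contains times $a_k$ at which $\int\kappa^2\to0$.

If $x_0\notin\Sigma$, then $\mathcal C=0$. It follows that $\mu_t(B_r(x_0))=o(r)$ uniformly for $|t-t_0|\leq r^2$. By Lemma \ref{supp}(2), $(x_0,t_0)\notin\spt\mu$.

Next suppose that in a disc $U_{8\varrho}(p)$ the cone $\mathcal C$ is a diameter with multiplicity $m\geq1$. Then Theorem \ref{sheet} applies there. The $r_k$ were arbitrary and the $j_k$ were subject only to lower bounds. So its conclusion holds for every small $r$ and all $j$ large depending on $r$. Letting $j\to\infty$ gives the following statement.
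\begin{itemize}
\item[(S)] Let $A,\beta>0$. For all small $r$ and $|t|\leq A$, the rescaling by $1/r$ about $x_0$ of $\mu_{t_0+r^2t}$ is, in the square of side $2\varrho$ centered at $p$ and aligned with the diameter, the sum of $m$ graphs $u_1\leq\dots\leq u_m$. These are smooth, move by curvature, and have $C^2$ norm at most $\beta$.
\end{itemize}

{\it Step 2: points away from the junctions.} Let $x_0\in\Sigma\setminus J$. The limit arcs through $x_0$ do not cross, so $\mathcal C$ is a line of some multiplicity $m$. Apply (S) with $p=0$. For small $r$, all $m$ graphs pass through $x_0$ at time $t_0$. By \eqref{lin} and the strong maximum principle, they coincide at time $t_0$. Hence $\Sigma\setminus J$ is a smooth embedded $1$-manifold.

By Lemma \ref{static}(2), the interior of each limit edge is immersed in this manifold. If the edge is an arc, its ends tend to $J$, so its interior maps bijectively onto a component of $\Sigma\setminus J$. If it is closed, it covers a closed component. The covering has degree one, because an embedded closed curve in an annulus winds at most once.

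{\it Step 3: unit density.} Suppose that two different long edges $\gamma^j,\tilde\gamma^j$ converge to the same component. If they are closed, they bound an annulus whose area tends to $0$. This annulus contains a cell, contrary to \eqref{noghost}.

If they are arcs, then by Lemma \ref{static}(2) their corresponding ends are joined by paths of short edges. Follow $\gamma^j$, one of these paths, $\tilde\gamma^j$ backwards, and the other path. This is a closed curve in $\Gamma^j(t_0)$ which traverses $\gamma^j$ exactly once. So its winding number is nonzero on one of the cells adjacent to $\gamma^j$. On the other hand, it is uniformly close to a loop which runs along the limit arc and back. Its winding number therefore vanishes outside an $o(1)$-neighborhood of that arc. The cell has area tending to $0$, again contrary to \eqref{noghost}.

Thus $V_{t_0}=|\Sigma|$, and $m=1$ in Step 2. Near a point of $\Sigma\setminus J$, the network $\Gamma^j(t_0)$ is a single graph between two different phases, and this passes to the limit. We have proved (a) and (c) of Definition \ref{good}.

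{\it Step 4: the legs at $q\in J$ have distinct directions.} Suppose that $q=0$ and that $m\geq2$ legs are tangent to the positive $x$-axis. The other directions are at least $60$ degrees away. So (S) applies in $U_{1/2}((1,0))$ at every small scale, and we take $A=2\beta^{-2}$. The ordered graphs are determined by $\mu_t$, so those obtained at different scales agree on overlaps. For some $\rho>0$, the difference $w=u_m-u_1\geq0$, in the original coordinates, is thus defined near
\[
P=\{(x,t):0<x\leq\rho,\ 0\leq t_0-t\leq x^2/\beta^2\}.
\]
It solves \eqref{lin} with $|a-1|\leq\beta^2$ and $|b|\leq2\beta^2/x$. By Step 3, $w(x,t_0)>0$. Since the legs are $W^{2,2}$ and tangent at $0$, we also have $w(x,t_0)\leq Cx^{3/2}$.

We contradict this with a barrier of Hopf type. Put $z=\beta^2(t_0-t)/x^2\in[0,1]$ and $\psi=x^{5/4}(1-z)^2$. Then
\[
\psi_{xx}=x^{-3/4}\Big(\tfrac5{16}(1-z)^2-2z(1-z)+8z^2\Big)\geq c_0x^{-3/4},
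\]
where $c_0>0$ is an absolute constant, because the quadratic form is positive definite. Also $|\psi_t|+|b\psi_x|\leq C\beta^2x^{-3/4}$ with an absolute constant $C$. So $\psi$ is a strict subsolution if $\beta$ was chosen small.

Choose $0<\vartheta<\rho^2/\beta^2$ such that $w(\rho,t)>0$ for $t\in[t_0-\vartheta,t_0]$. By the strong maximum principle, $w>0$ on the compact slice $P\cap\{t=t_0-\vartheta\}$. Also $\psi=0$ where $z=1$, and $\psi\to0$ as $x\to0$. For small $c>0$, the maximum principle therefore gives $w\geq c\psi$ on $P\cap\{t\geq t_0-\vartheta\}$. Hence $w(x,t_0)\geq cx^{5/4}$, a contradiction.

{\it Step 5: the junctions.} By \eqref{noghost}, the cluster at $q$ contains no cycle. It is a tree with $k\geq3$ legs and $k-2$ junctions. After a rotation, the directions of the legs are distinct sixth roots of unity with sum zero. So $k\in\{3,4,6\}$.

If $k=6$, some junction of the tree carries two legs. These are consecutive in the cyclic order and make an angle of $120$ degrees, which is impossible when all six directions occur. If $k=3$, then $q$ is a triple junction.

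If $k=4$, the cluster is one short edge, and the angles are $60,120,60,120$ degrees. The two narrow sectors adjoin the short edge, so they have different phases. Adjacent sectors also have different phases. Suppose the two wide sectors had the same phase. In a disc about $q$ of radius $o(1)$, replace the network by two disjoint arcs which close off the narrow sectors. This removes two junctions, splits no cell, and is a reduction of cost $o(1)$. Then $(\mu_{t_0},E(t_0))$ would be of class $M-1$, contrary to the hypothesis. This proves (b). \epf

\begin{prop}\label{induct}
If $(\sigma,E)$ is of class $M$, there is a flow of grains with $\|V_0\|\leq\sigma$ and $E(0)=E$ for which a.e.\ $t>0$ is good.
\end{prop}
\pf We use induction on $M$. No pair is of class $0$. Apply Propositions \ref{exist} and \ref{limit} to the networks in the definition of class $M$, and put
\[
t_1=\inf\{t\geq0:(\mu_t,E(t))\text{ is of class }M-1\}.
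\]
By Theorem \ref{unit}, a.e.\ $t\in(0,t_1)$ is good. If $t_1=\infty$, we are done.

Otherwise, as $t$ decreases to $t_1$, we have $E(t)\to E(t_1)$, and by \eqref{brakke} every limit of $\mu_t$ is at most $\mu_{t_1}$. A diagonal argument shows that $(\mu_{t_1},E(t_1))$ is of class $M-1$. Apply the induction hypothesis to this pair and concatenate at $t_1$. \epf

\section{Proof of Theorem \ref{main}}
Put $\sigma_0=\Ha\lfloor_{\Gamma_0^*}$ and $E_0=(E_{0,1},\dots,E_{0,N})$.

\begin{lemma}\label{init}
There are reduced networks in a fixed disc whose phases converge to $E_0$ and whose length measures converge to a measure at most $\sigma_0$. If $\R^2\setminus\Gamma_0$ has finitely many components, their complexities can be taken bounded.
\end{lemma}
\pf The sets $E_{0,i}$ have locally finite perimeter. By \cite{BCG}, in a large square about $\Gamma_0$ there are polygonal partitions which converge to $E_0$ in $L^1$, with convergence of the total length of the interfaces. By lower semicontinuity, their length measures converge to $\sigma_0$.

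The length near the boundary of the square tends to $0$. So the boundary of some slightly smaller concentric square misses the interfaces and lies in the phase of the unbounded component of $\R^2\setminus\Gamma_0$. Extend the partition by that phase outside. Replace each vertex of degree greater than $3$ by a tiny trivalent tree. Cleaning then proves the first assertion.

Now suppose that the components are $C_1,\dots,C_n$, and consider the graphs before cleaning. In a closed square contained in $C_l$, their length tends to $0$. The horizontal and vertical segments across the square which miss the graph form a connected set, and this set fills all but $o(1)$ of its area. Any compact subset of $C_l$ is covered by a finite connected family of overlapping squares of this kind. Hence one cell contains all but $o(1)$ of the area of $C_l$. Call these at most $n$ cells principal. The other cells have total area $o(1)$.

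As long as some cell contains no principal cell, choose such a cell adjacent to one which does. Give it the phase of that neighbor and erase an edge between them. At the end there are at most $n$ cells, and the phases have changed on an area $o(1)$. After cleaning, the complexity is at most $3n$. \epf

If there are finitely many components, then $(\sigma_0,E_0)$ is of some class $M$. Proposition \ref{induct} gives a flow satisfying (3) with $\tau=0$.

In general, apply Propositions \ref{exist} and \ref{limit} to the networks of Lemma \ref{init}. Choose $t_*\in(0,\tau)$ with $\liminf_jK_j(t_*)<\infty$. By Lemma \ref{static}, $(\mu_{t_*},E(t_*))$ is of some class $M$. Concatenate at $t_*$ with the flow of Proposition \ref{induct}. This proves (3).

In both cases $\|V_0\|\leq\sigma_0$, so \eqref{brakke} gives the inequality in (1). We may replace $V_0$ by $|\Gamma_0|$, since increasing the initial measure preserves Definition \ref{fg}.

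It remains to choose open representatives of the phases. Let $Z=\spt\mu\cup(\Gamma_0\times\{0\})$. By Lemma \ref{supp}(3), the slice of $Z$ at $t=0$ is $\Gamma_0$. In a small space-time box disjoint from $Z$, we have $\nabla\chi_{E_i(t)}=0$ for a.e.\ $t$. By continuity in $L^1$, a single phase fills the box at all times. Let $S_i$ be the set of points outside $Z$ near which this phase is $i$. These sets are open and disjoint, and they cover the complement of $Z$.

By Lemma \ref{supp}(1), every slice of $Z$ has zero area. We may therefore take $E_i(t)$ to be the slice of $S_i$, and then $E_i(0)=E_{0,i}$. The slices of $Z$ have no interior points, so they equal $\cup_i\partial E_i(t)$. This proves (1) and (2). \epf

\section{Additional comments}
\subsection{Infinitely many initial grains}
We have not proved Theorem \ref{main} with $\tau=0$ for arbitrary $\Gamma_0$. The induction in Proposition \ref{induct} starts from the first time at which the complexity can be lowered. With infinitely many initial cells such times may accumulate at $0$, and each restart changes the later flow. We do not know whether the conclusion is true in this case.

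\subsection{Crossings}
For $N\geq4$ we have not excluded crossings on a set of times of positive measure. A crossing of four different phases can be resolved so as to shorten the network. This does not lower the complexity, so our induction does not control how often it would be needed.

\subsection{Other settings}
The flow in Theorem \ref{main} is selected by restarts. We do not claim that every flow produced by the schemes of \cite{KT,ST} has unit density, and we neither use nor prove the multiplicity-one conjecture for networks. Unbounded initial data, which are allowed in \cite{KT}, are not treated. The proof relies on planar topology and gives no information for $n\geq2$.

\end{document}
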